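\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}[theorem]{Result}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\renewcommand{\epsilon}{\varepsilon}

\title{On the exact minimum number of directions,\\ and the sets that attain it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1970, Scott asked for the minimum number of directions determined by $n$ non-coplanar points in $\R^3$. The answer is known for odd $n$. We show that it is $2n-3$ for all large even $n$. More generally, for every $d\ge3$ and all large $n$, the minimum over sets spanning $\R^d$ is $(d-1)(n-d)+1$ if $n$ is odd, and $(d-1)(n-d+1)+1$ if $n$ is even. We prove that every large set within a constant of the minimum is covered by $d-1$ planes through a line, and that for odd $n$ the extremal sets fall into three families. The proof adapts a projection argument that was developed to bound the size of linear sets.
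\end{abstract}

\section{Introduction}

The directions determined by a finite point set $P$ are the parallel classes of the lines joining two of its points. We denote their number by $D(P)$. Over finite fields, lower bounds on $D(P)$ control the size of blocking sets and linear sets. Over the reals, the subject starts with two questions of Scott \cite{Scott}, who asked for the minimum of $D(P)$ in the plane and in space. Ungar answered the first one.

\begin{result}[\cite{Ungar}]\label{res:Ungar}
A set of $n$ non-collinear points determines at least $2\lfloor n/2\rfloor$ directions.
\end{result}

The second question is harder. After work of Blokhuis and Seress \cite{BS}, Pach, Pinchasi and Sharir settled it for sets without three collinear points \cite{PPS1}. For arbitrary sets they proved the following.

\begin{result}[\cite{PPS2}]\label{res:PPS}
A set of $n\ge6$ non-coplanar points in $\R^3$ determines at least $2n-5$ directions if $n$ is odd, and at least $2n-7$ directions if $n$ is even.
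\end{result}

The first bound is sharp. For even $n$, the best known examples have $2n-3$ directions, and the exact value was left open. In general dimension the minimum is conjectured to be at least $(d-1)n-O(d^2)$, see \cite[Conjecture 1.1]{AP}. Alon and Pinchasi recently found its order of magnitude.

\begin{result}[\cite{AP}]
A set of $n$ points spanning $\R^d$, $d\ge2$, determines at least $dn/48$ directions.
\end{result}

In this article we find the exact minimum in every dimension, provided that $n$ is large. Define
\[
f_d(n)=\begin{cases}(d-1)(n-d)+1&\text{if $n$ is odd,}\\ (d-1)(n-d+1)+1&\text{if $n$ is even.}\end{cases}
\]

\begin{theorem}\label{thm:exact}
For every $d\ge3$ there is an $n_0$ such that for all $n\ge n_0$, the minimum number of directions determined by $n$ points spanning $\R^d$ equals $f_d(n)$. In particular, the answer to Scott's question in $\R^3$ is $2n-3$ for large even $n$.
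\end{theorem}

We deduce this from a structure theorem. Call a set spanning $\R^d$ a \emph{book} if it is covered by $d-1$ planes (the \emph{pages}) through a common line (the \emph{spine}), and its points in at least one page are not collinear.

\begin{theorem}\label{thm:structure}
For every $d\ge3$ and $C\ge0$ there is an $n_0$ such that every set $P$ of $n\ge n_0$ points spanning $\R^d$ with $D(P)\le(d-1)n+C$ is a book.
\end{theorem}

This also gives access to the case of equality. A non-collinear planar set $S$ is called \emph{critical} if $D(S)=|S|-1$. By Result~\ref{res:Ungar}, critical sets have odd size.

\begin{theorem}\label{thm:extremal}
Let $d\ge3$, let $n$ be odd and sufficiently large, and let $P$ be a set of $n$ points spanning $\R^d$ with $D(P)=f_d(n)$. Then one of the following holds, and each case occurs.
\begin{enumerate}[(i)]
\item $P$ consists of a critical planar set that is symmetric about one of its points $o$, together with $d-2$ pairs of points symmetric about $o$.
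\item $P$ is covered by $2d-1$ parallel lines.
\item $P$ is covered by $d$ concurrent lines.
\end{enumerate}
\end{theorem}

Our method comes from the theory of linear sets. A linear set $L_U$ is the set of directions determined by an $\mathbb F_q$-subspace $U$ of an affine space over an extension field. Extending work of De Beule and Van de Voorde \cite{DV}, Adriaensen and Santonastaso \cite{AS} proved the following.

\begin{result}[{\cite[Theorem 1.4]{AS}}]
Suppose that $L_U$ has rank $k>r$ and meets an $(r-1)$-space $\Sigma$ in a canonical subgeometry. Then $|L_U|\ge q^{k-1}+\dots+q^{k-r}+|L_{\overline U}|$, where $L_{\overline U}$ is the projection of $L_U$ from $\Sigma$.
\end{result}

Their proof slices $L_U$ by the subspaces through $\Sigma$ and applies a lower-dimensional bound in each slice. The slices add up to a main term plus the size of the projection. Lemma~\ref{lm:projection} below is the real version of this argument, with Ungar's theorem applied in the slices. A real point set is not homogeneous, so the fibres of the projection have different sizes. We handle this with a weighted inequality (Lemma~\ref{lm:weighted}), whose case of equality is very rigid. Sets without a line containing many points are treated with tools from additive combinatorics. We do not obtain an explicit value of $n_0$.

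\bigskip
\textbf{Structure of the paper.}
Section~\ref{sec:prelim} collects the tools we need. Section~\ref{sec:bounds} contains the projection bound, the weighted inequality, and the exact bound for books. Section~\ref{sec:structure} is devoted to Theorem~\ref{thm:structure}. In Section~\ref{sec:min} we give constructions attaining the minimum, and we prove Theorems~\ref{thm:exact} and~\ref{thm:extremal}.

\section{Preliminaries}\label{sec:prelim}

All point sets are finite. A \emph{connecting line} of a set contains at least two of its points. We write $D(A,B)$ for the number of directions of lines joining a point of $A$ to a different point of $B$. A \emph{homothety} is a map $x\mapsto\lambda x+t$ with \emph{ratio} $\lambda\ne0$. We regard a translation as having its centre at infinity. A homothety other than the identity that permutes a set of at least two points is the reflection in the centroid of that set.

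\subsection{Directions}

The point $c$ in the next lemma is Jamison's \emph{centrex} \cite{Jamison}. We derive the lemma from Ungar's argument.

\begin{lemma}\label{lm:centrex}
Let $S$ be critical. There is a point $c\in S$ such that every line through $c$ has equally many points of $S$ on its two open half-lines. If a line $\ell$ in the plane of $S$ contains an even number of points of $S$, then the points of $S$ on the more populous open side of $\ell$ are not collinear.
\end{lemma}

\begin{proof}
Let $|S|=2k+1$. Order $S$ by a linear functional that makes a full turn. The order changes in $2D(S)$ moves. Place a barrier between positions $k$ and $k+1$, and say that a move has order $r$ if it takes $r$ points across the barrier in each direction. Consecutive moves of positive order are less than a half-turn apart, since $S$ is not collinear. Ungar's argument (\cite{Ungar}, see also \cite{AZ}) shows that if their orders are $r$ and $r'$, then at least $r+r'-1$ moves lie between them. Hence $2D(S)$ is at least the total number of crossings of the barrier. Every point that is not always in position $k+1$ crosses at least twice. As $D(S)<|S|$, some point $c$ is always in position $k+1$. This proves the first claim.

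Lines through $c$ contain an odd number of points, so $c\notin\ell$. Every connecting line through $c$ has an open half-line on the same side of $\ell$ as $c$. So this side contains more than half of $S$, including two points of every connecting line through $c$.
\end{proof}

\begin{remark}\label{rk:homothety}
Let $p\neq q$ be points outside a flat $\Phi$ with $\langle\Phi,p\rangle=\langle\Phi,q\rangle$. Let $g_{pq}$ be the homothety that maps $p$ to $q$, and whose centre is the point where the line $pq$ meets the projective closure of $\Phi$. It preserves every flat through $\Phi$, and $px$ is parallel to $q\,g_{pq}(x)$. Hence
\[
D(\{p,q\},X)=|X\cup g_{pq}X|
\]
whenever $X$ lies in a flat through $\Phi$ that does not contain $p$.
\end{remark}

The next lemma rests on the usual chain argument for product sets in ordered groups, cf.\ \cite{BF}.

\begin{lemma}\label{lm:cross}
Let $\Phi_1\ne\Phi_2$ be $(r+1)$-flats through an $r$-flat $\Phi$, $r\ge0$, and let $A\subset\Phi_1\setminus\Phi$ and $B\subset\Phi_2\setminus\Phi$ be non-empty. Let $A^+,A^-$ be the parts of $A$ on the two sides of $\Phi$, with $|A^+|\ge|A^-|$, and likewise for $B$.
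\begin{enumerate}[(1)]
\item $D(A,B)\ge|A|+|B|-2$, and equality implies $|A^+|=|A^-|$ and $|B^+|=|B^-|$.
\item If $|A|$ and $|B|$ are odd, and neither $A^+$ nor $B^+$ is collinear, then $D(A,B)\ge|A|+|B|$.
\item Suppose that equality holds in (1). If $|A|=2$, then the midpoint of $A$ lies in $\Phi$ and $B$ is symmetric about it. If $|A|,|B|\ge4$, then either $A^+,A^-,B^+,B^-$ lie on four parallel lines, parallel to $\Phi$, or $A$ and $B$ lie on two lines that meet in $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the points of $\Phi_1$ as $(x,s,0)$ and those of $\Phi_2$ as $(y,0,t)$, with $x,y\in\R^r$. The direction joining them is encoded by $((y-x)/s,\,t/s)$.

First let $A^-=B^-=\emptyset$, so that we may take $s,t>0$. Then $D(A,B)=|A^{-1}B|$ in the group $\R^r\times\R_{>0}$ with product $(x,s)(y,t)=(x+sy,st)$. Comparing first $s$, and then $x$ lexicographically, gives a bi-invariant order. Let $a_1<a_2<\dots$ be the elements of $A^{-1}$ and $b_1<b_2<\dots$ those of $B$. Every monotone path through the array $(a_ib_j)$ consists of $|A|+|B|-1$ distinct products. If there are no others and $|A|,|B|\ge2$, then $a_ib_{j+1}=a_{i+1}b_j$ for all $i,j$. So $A$ and $B$ lie in right cosets of the cyclic group generated by $a_1^{-1}a_2$. This means that they lie on two lines that meet in the projective closure of $\Phi$.

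In general, the sign of $t/s$ separates the directions of $(A^+,B^+)$ and $(A^-,B^-)$ from those of $(A^+,B^-)$ and $(A^-,B^+)$. So if $B^-\ne\emptyset$, then
\[
D(A,B)\ge D(A^+,B^+)+D(A^+,B^-)\ge2|A^+|+|B|-2,
\]
and symmetrically if $A^-\ne\emptyset$. This gives (1). Under the hypothesis of (2) we have $D(A^+,B^+)\ge|A^+|+|B^+|$, and (2) follows in the same way.

The first part of (3) follows from Remark~\ref{rk:homothety}. In the second part, all four pairs $(A^\pm,B^\pm)$ attain equality. So the four sets lie on lines through one point $o$ of the projective closure of $\Phi$. Moreover, $(A^+,B^+)$ and $(A^-,B^-)$ determine the same directions. If $o$ is finite, these two pairs therefore span the same plane, which meets each $\Phi_i$ in a single line.
\end{proof}

\subsection{Incidences and sumsets}

\begin{result}[\cite{ST}]\label{res:ST}
There are $O((Nm)^{2/3}+N+m)$ incidences between $N$ points and $m$ lines of a real projective space. Hence $O(N^2/k^3+N/k)$ lines contain at least $k\ge2$ of the points, and $O(N^2/K+\theta N^2)$ pairs of points lie on lines containing between $K$ and $\theta N$ of the points.
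\end{result}

\begin{result}[\cite{Elekes}, see also \cite{PRRW}]\label{res:Elekes}
For every $\alpha>0$ there is an $\alpha'>0$ with the following property. If $A\subset\R$, and at least $\alpha|A|$ lines, neither horizontal nor vertical, each contain at least $\alpha|A|$ points of $A\times A$, then at least $\alpha'|A|$ of these lines are parallel or concurrent.
\end{result}

Let $E(A,B)$ be the number of solutions of $a-b=a'-b'$ with $a,a'\in A$ and $b,b'\in B$, and let $kA$ denote the $k$-fold sumset.

\begin{result}\label{res:additive}
Let $A\subset\R^d$ and $K\ge1$.
\begin{enumerate}[(1)]
\item (Balog--Szemer\'edi--Gowers, see \cite{TV}.) If $E(A,A)\ge|A|^3/K$, then some $X\subset A$ satisfies $|X|\ge c|A|$ and $|X+X|\le|A|/c$, where $c=c(K)>0$.
\item (Pl\"unnecke--Ruzsa, see \cite{TV}.) If $|A+A|\le K|A|$, then $|kA-lA|\le K^{k+l}|A|$.
\item (Sanders \cite{Sanders}.) If $|A+A|\le K|A|$ and $k\geq1$, then there is a set $S\ni0$ with $kS\subset2A-2A$ and $|S|\ge c|A|$, where $c=c(K,k)>0$.
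\end{enumerate}
\end{result}

The following form of the $3k-4$ theorem is usually stated for integers. The real case reduces to that one by Ruzsa's inequality for sumsets in several dimensions \cite{Ruzsa}.

\begin{result}[\cite{LS,Stanchescu}, see {\cite[Chapter 7]{Gr}}]\label{res:3k-4}
Let $A,B\subset\R$ and $|A+B|=|A|+|B|-1+h$, with $h\le\min\{|A|,|B|\}-4$. Then $A$ and $B$ lie in arithmetic progressions with the same difference, of lengths at most $|A|+h$ and $|B|+h$.
\end{result}

We need two consequences of these results.

\begin{lemma}\label{lm:radial}
For every $K\ge1$ there is an $\epsilon>0$ with the following property. Let $X$ and $Y$ be sets in the real projective plane. Suppose that $X$ has at least $R$ points off every line, and that $2\le|Y|\le\epsilon R$. Then some $y\in Y$ lies on at least $K|Y|$ lines containing a point of $X\setminus\{y\}$.
\end{lemma}

\begin{proof}
Suppose not, and put $s=|Y|$. A line with more than $Ks$ points of $X$ must contain $Y$, so there is at most one such line. Delete its points and those of $Y$ from $X$. Now $N=|X|\ge s/(2\epsilon)$, and every line has at most $Ks$ points of $X$. Thus $N\le K^2s^2$, so $s$ is large if $\epsilon$ is small. Summing over the lines that meet both sets gives
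\[
\sum_\ell|\ell\cap Y|\le Ks^2,\qquad \sum_\ell|\ell\cap Y|\,|\ell\cap X|=sN.
\]
Fix a small $\eta>0$. At most $2/\eta^2$ lines have $|\ell\cap Y|\ge\eta s$, and they contribute at most $2Ks^2/\eta^2$ to the second sum. Let $m_j$ be the number of other lines with $2^j\le|\ell\cap Y|<2^{j+1}$. Then $m_j=O(s^2/8^j+s/2^j)$ for $j\ge1$. By Result~\ref{res:ST}, these lines contribute
\[
O\Big(\sum_{2^j<\eta s}2^j\big((m_jN)^{2/3}+m_j+N\big)\Big)=O\big(Ks^{4/3}N^{2/3}+Ks^2+\eta sN\big).
\]
If we choose first $\eta$ and then $\epsilon$ small enough, the total is less than $sN$, a contradiction.
\end{proof}

Let $m_\gamma(Z)$ be the largest number of points of $Z$ on a line with direction $\gamma$.

\begin{lemma}\label{lm:long}
For all $K,T\ge2$ there is a $c>0$ such that if $|Z+Z|\le K|Z|$ and $|Z|\ge1/c$, then
\[
\sum_{\gamma:\ m_\gamma(Z)\ge T}m_\gamma(Z)\ge c|Z|.
\]
\end{lemma}

\begin{proof}
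Take $S$ from Result~\ref{res:additive}(3), with $k\ge TK^5$. Let $\gamma$ be a line through $0$ and another point of $S$, and put $V=\gamma\cap(2Z-2Z)$. Then $|V|\ge\max\{k,|S\cap\gamma|\}$. Since $Z$ meets at least $|Z|/m_\gamma(Z)$ lines parallel to $\gamma$, we have $|V||Z|/m_\gamma(Z)\le|Z+V|\le K^5|Z|$. So $m_\gamma(Z)\ge\max\{T,|S\cap\gamma|/K^5\}$. Now sum over $\gamma$.
\end{proof}

\section{General bounds}\label{sec:bounds}

\subsection{Projecting along a direction}

\begin{definition}
Let $Q$ be a point set with weights $u_x\ge0$, and let $u(L)$ be the total weight of the points of $Q$ in $L$. Let $M_\gamma(Q,u)$ be the maximum of $u(L)$ over the connecting lines $L$ with direction $\gamma$, or $0$ if there are none. Put $G(Q,u)=\sum_\gamma M_\gamma(Q,u)$.
\end{definition}

Let $P$ span $\R^d$, and let $\delta$ be a direction determined by $P$. The projection $Q$ of $P$ along $\delta$ spans $\R^{d-1}$. The \emph{fibre} of $x\in Q$ is the set of points of $P$ above $x$. We denote its size by $w_x$, and put $u_x=w_x-1$. Let $v(\gamma)$ be the number of directions of $P$ that project to the direction $\gamma$.

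\begin{lemma}\label{lm:projection}
Let $L$ be a connecting line of $Q$ with direction $\gamma$. Then $v(\gamma)\ge1+u(L)$, and if $u(L)>0$ then also $v(\gamma)\ge w(L)-2$. In particular,
\[
D(P)=1+\sum_\gamma v(\gamma)\ge1+D(Q)+G(Q,u).
\]
\end{lemma}

\begin{proof}
We may assume that $u(L)>0$. Then the $w(L)$ points above $L$ are not collinear, so by Result~\ref{res:Ungar} they determine at least $w(L)-2$ directions other than $\delta$. This is at least $1+u(L)$ if $|L\cap Q|\ge3$. If $L\cap Q=\{x,y\}$, then the slopes between the two fibres form a dilate of their difference set, which has at least $w_x+w_y-1=1+u(L)$ elements.
\end{proof}

To bound $G$ we use isotropic position. Normalizations of this kind have been used in incidence geometry before, see \cite{DH}.

\begin{lemma}\label{lm:weighted}
If $Q$ spans $\R^e$, then $G(Q,u)\ge e\,u(Q)$. Suppose that equality holds and all weights are positive. Then there are an origin and an inner product such that for every direction $\gamma$ determined by $Q$:
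\begin{enumerate}[(E1)]
\item every connecting line $L$ with direction $\gamma$ has $u(L)=M_\gamma(Q,u)$, and the weighted centroid of $L\cap Q$ lies in $\gamma^\perp$;
\item every point of $Q$ that is on no connecting line with direction $\gamma$ lies in $\gamma^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity and scaling, we may assume that the weights are positive and $u(Q)=1$. Put the origin at the weighted centroid. Choose the inner product so that $\sum_xu_x\langle x,z\rangle^2=|z|^2$ for all $z$. Then
\[
\sum_{\{x,y\}\subset Q}u_xu_y|x-y|^2=\sum_xu_x|x|^2=e.
\]
Let $z$ be a unit vector with direction $\gamma$. The pairs with direction $\gamma$ contribute
\[
\sum_L\Big(u(L)\sum_{x\in L}u_x\langle x,z\rangle^2-\Big(\sum_{x\in L}u_x\langle x,z\rangle\Big)^2\Big)\le M_\gamma(Q,u)\sum_{x\in Q}u_x\langle x,z\rangle^2=M_\gamma(Q,u)
\]
to the left-hand side, where $L$ runs over the connecting lines with direction $\gamma$. Summing over $\gamma$ gives the inequality. Equality for $\gamma$ forces (E1) and (E2).
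\end{proof}

\subsection{The bound for books}

\begin{lemma}\label{lm:collinear}
Let $X$ be a non-collinear set of $N$ points in a plane $\pi$. Let $B$ be a set of $b\ge2$ points outside $\pi$, on a line that meets the projective closure of $\pi$ in $o$. Let $k\ge2$ be the number of lines $L$ of $\pi$ through $o$ for which $X_L=X\cap L\setminus\{o\}$ is non-empty. The number of directions of $X\cup B$ not parallel to $\pi$ is at least
\begin{enumerate}[(1)]
\item $N+k(b-1)$, if $B$ lies on one side of $\pi$;
\item $N+k(b-2)+k'+|\{o\}\setminus X|$ otherwise, where $k'$ counts those of the $k$ lines for which $b$ or $|X_L|$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
The planes $\langle L,B\rangle$ have only the direction of the line of $B$ in common. If $o$ is finite, count this direction once, and bound each $D(X_L,B)$ by Lemma~\ref{lm:cross}(1) with $\Phi=\{o\}$. If $o$ is at infinity, then $D(X_L,B)=|X_L-B|\ge|X_L|+b-1$.
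\end{proof}

The next bound holds for all $n$.

\begin{proposition}\label{prop:book}
A book $P\subset\R^d$ with $n$ points satisfies $D(P)\ge f_d(n)$.
\end{proposition}

\begin{proof}
Let $\ell$ be the spine, and let $\pi$ be a page such that $X=P\cap\pi$ is not collinear. Put $N=|X|$ and $A=X\setminus\ell$. Let $B_1,\dots,B_{d-2}$ be the sets of points off $\ell$ in the other pages, with sizes $b_i$. Since $P$ spans $\R^d$, these sets are non-empty and the pages are independent modulo $\ell$. Let $D_i$ be the number of directions of $X\cup B_i$ not parallel to $\pi$, and write
\[
D(X)=N-1+\epsilon_0,\qquad D_i=N+2b_i-4+\epsilon_i,\qquad D(B_i,B_j)=b_i+b_j-2+\epsilon_{ij}.
\]
These numbers count disjoint sets of directions. Adding them gives
\begin{equation}\label{eq:book}
D(P)\ge(d-1)(n-d)+1+\epsilon_0+\sum_i\epsilon_i+\sum_{i<j}\epsilon_{ij}.
\end{equation}
By Result~\ref{res:Ungar}, $\epsilon_0\ge0$, with strict inequality if $N$ is even. By Lemma~\ref{lm:cross}(1), $\epsilon_{ij}\ge0$, with strict inequality if $b_i$ or $b_j$ is odd. We claim that
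\begin{equation}\label{eq:claim}
\epsilon_i\ge0,\qquad \epsilon_i\ge1\text{ if $N$ is even},\qquad \epsilon_0+\epsilon_i\ge2\text{ if $N$ and $b_i$ are odd}.
\end{equation}

If $b_i=1$, or if $B_i$ is collinear and on one side of $\pi$, then $\epsilon_i\ge2$. If $B_i$ is collinear and meets both sides, then Lemma~\ref{lm:collinear}(2) gives
\begin{equation}\label{eq:col}
\epsilon_i\ge(k-2)(b_i-2)+k'+|\{o\}\setminus X|.
\end{equation}
If $N$ is even, then $o\notin X$ or $k'\ge1$. If $b_i$ is odd, then $k'=k\ge2$. So \eqref{eq:claim} holds.

Now suppose that $B_i$ is not collinear, and let $S=B_i\cup(P\cap\ell)$. Then $D_i\ge D(S)-1+D(A,B_i)$, so
\begin{equation}\label{eq:noncol}
\epsilon_i\ge\big(D(S)-|S|+1\big)+\big(D(A,B_i)-|A|-b_i+2\big).
\end{equation}
Both terms are non-negative. If both vanish, then $|S|$ is odd and $|A|,b_i$ are even, so $N$ is odd. Finally, let $N$ and $b_i$ be odd. The second term is then positive, so we are done unless $X$ and $S$ are both critical. In that case $|P\cap\ell|$ is even and $|A|$ is odd. By Lemma~\ref{lm:centrex}, $A^+$ and $B_i^+$ are not collinear, so the second term is at least $2$ by Lemma~\ref{lm:cross}(2). This proves \eqref{eq:claim}.

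For odd $n$ the result now follows from \eqref{eq:book}. Let $n$ be even. If $N$ is even, then $\epsilon_0+\sum_i\epsilon_i\ge d-1$. If $N$ is odd, then some $b_i$ is odd, and $\epsilon_0+\epsilon_i+\sum_{j\ne i}\epsilon_{ij}\ge2+(d-3)=d-1$.
\end{proof}

\section{The structure of sets with few directions}\label{sec:structure}

We prove Theorem~\ref{thm:structure} by induction on $d$. By Result~\ref{res:Ungar}, the induction hypothesis and Proposition~\ref{prop:book}, we may use that for $2\le e<d$,
\begin{equation}\label{eq:ind}
D(Q)\ge(e-1)|Q|-O(1)\qquad\text{for every $Q$ spanning $\R^e$.}
\end{equation}
Throughout this section, $P$ runs through a sequence of spanning sets whose size $n$ tends to infinity. The symbols $O$, $o$ and $\Omega$ refer to this sequence. We pass to subsequences freely, and all conclusions are meant along a subsequence. After choosing a direction $\delta$, we use the notation $Q,w,u,v$ of Section~\ref{sec:bounds}.

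\subsection{Sets with a rich line}

\begin{lemma}\label{lm:bounded}
Suppose that $P$ spans $\R^{r+1}$, $r\ge2$, and that $D(P)\le(r+o(1))n$. Suppose that $|Q|=O(1)$, and that the set $H$ of points with fibres of size $\Omega(n)$ spans $\R^r$, the other fibres having size $o(n)$. Then either $Q=H$ is the vertex set of a simplex, or in suitable affine coordinates
\[
\{\pm\e_1,\dots,\pm\e_r\}\subseteq H\subseteq Q\subseteq\{0,\pm\e_1,\dots,\pm\e_r\}.
\]
\end{lemma}

\begin{proof}
We may assume that the pattern of collinear triples and parallel pairs in $Q$ is fixed, and that $u_x/n\to\omega_x$ for every $x$. The number $G(Q,\omega)$ depends only on this pattern and on $\omega$. Lemmas~\ref{lm:projection} and~\ref{lm:weighted} give
\[
r\le G(H,\omega)\le G(Q,\omega)\le r.
\]
So $H$ satisfies (E1) and (E2), and every direction joining $H$ to $Q\setminus H$ is determined by $H$. Moreover,
\begin{equation}\label{eq:tight}
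v(\gamma)=M_\gamma(H,\omega)\,n+o(n)\qquad\text{for every direction $\gamma$ of $H$.}
\end{equation}

\emph{Step 1: every non-collinear plane section of $H$ is a triangle, or a parallelogram with or without its centre.}
Let $x_0,\dots,x_{h-1}$ be the vertices of the convex hull of the section, in cyclic order. Say that $x_i$ \emph{misses} a direction of the section if no connecting line through $x_i$ has that direction. If $x_i$ missed two directions, then by (E2) it would be orthogonal to all directions of the plane. By (E1) it would be the centroid of every connecting line of the section through it, which is impossible for a vertex. So the direction of $x_{i-1}x_{i+1}$ is the only one that $x_i$ misses.

This has two consequences. First, $x_i$ is the only point of $H$ in the triangle $x_{i-1}x_ix_{i+1}$ off the side $x_{i-1}x_{i+1}$. Indeed, joining another such point to $x_{i-1}$ or $x_{i+1}$ would give a second missed direction. Secondly, if $h\ge4$ then $x_{i-1}x_{i+2}$ is parallel to $x_ix_{i+1}$. Otherwise, say that $x_{i+2}$ is farther from the line $x_ix_{i+1}$ than $x_{i-1}$ is. Then $x_{i+1}$ misses the direction of $x_{i-1}x_{i+2}$, as well as that of $x_ix_{i+2}$. These two facts settle the cases $h\le4$.

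Let $h\ge5$, and identify the fibre of $x_i$ with a set $F_i\subset\R$. Each edge contains exactly two points of $H$, so (E1) and \eqref{eq:tight} give $|F_{i+1}-F_i|\le|F_i|+|F_{i+1}|+o(n)$. By Result~\ref{res:3k-4}, each $F_i$ fills all but $o(n)$ places of an arithmetic progression. The difference $s$ of this progression is the smallest gap in $F_i$, and it is the same for all $i$. Two consecutive exterior angles of the polygon add up to less than $\pi$, so we may assume that $x_3-x_0=\kappa(x_2-x_1)$ with $\kappa>1$. The slopes above this direction include $F_2-F_1$, which lies in a progression with difference $s$. They also include $(F_3-F_0)/\kappa$, which contains $\Omega(n)$ disjoint pairs at distance $s/\kappa<s$. Hence there are at least $|F_1|+|F_2|+\Omega(n)$ such slopes, contradicting \eqref{eq:tight}.

\emph{Step 2: $H$ is a simplex, or a cross-polytope with or without its centre.}
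Let $x,y\in H$ be at maximum distance, let $L$ be their line, and let $\gamma$ be its direction. Suppose that $j$ planes through $L$ contain a point of $H\setminus L$. Each of them meets $H$ in a triangle, or in a parallelogram with diagonal $xy$. So no other connecting line is parallel to $L$, and $H\setminus L\subset\gamma^\perp$ by (E2). By (E1), $x,y\notin\gamma^\perp$. For $z\in H\setminus L$, a connecting line parallel to $xz$ or $yz$ has at most one point in $\gamma^\perp$. It therefore meets $H\cap L$ and lies in $\langle L,z\rangle$, so it passes through $x$ or $y$.

Now decrease $\omega_x$ and $\omega_y$ by a small $\epsilon>0$. This lowers $G(H,\omega)$ by at least $(2j+2)\epsilon$, and by Lemma~\ref{lm:weighted} it lowers it by at most $2r\epsilon$. So $j=r-1$, and the $j$ planes are independent modulo $L$.

It remains to exclude that one plane contains a triangle $xyz$ and another a parallelogram $xz_1yz_2$. In that case $xz$ is the only connecting line with its direction $\gamma'$. By (E2), $y,z_1,z_2\in\gamma'^\perp$, so $x=z_1+z_2-y\in\gamma'^\perp$. This contradicts (E1) for the line $xz$.

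\emph{Step 3: the remaining points.}
Let $z\in Q\setminus H$. Recall that $zx$ is parallel to a connecting line of $H$ for every $x\in H$. If $H$ is a simplex, use barycentric coordinates. Then every $z-\e_i$ has exactly two non-zero coordinates. If $z_i=0$ for some $i$, then $z$ is a vertex. Otherwise $r=2$ and $z=(1,1,1)$. Both are impossible.

If $H$ is a cross-polytope, then every $z\pm\e_i$ has at most two non-zero coordinates, and if it has two, they have the same absolute value. If $z_i=0$ for some $i$, this forces $z=0$. Otherwise $r=2$, $|z_1|+1=|z_2|$ and $|z_2|+1=|z_1|$, which is absurd.
\end{proof}

\begin{proposition}\label{prop:rich}
If $D(P)\le(d-1+o(1))n$ and some line contains $\Omega(n)$ points of $P$, then $P$ is a book.
\end{proposition}

\begin{proof}
Project along the direction of this line, and put $e=d-1$. Call a point of $Q$ \emph{heavy} if its fibre has size $\Omega(n)$. Since $G(Q,u)=O(n)$, a heavy point lies on $O(1)$ connecting lines. It suffices to cover $Q$ by $e$ concurrent lines, one of which is a connecting line through a heavy point.

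\emph{Case 1: there is a heavy point $a$, and all other fibres have size $o(n)$.}
Let $L_1,\dots,L_k$ be the connecting lines through $a$, with directions $\gamma_1,\dots,\gamma_k$. Obtain $u^*$ from $u$ by halving $u_a$. A line that avoids $a$ contains at most $k=O(1)$ points, so it has weight $o(n)$. Hence $M_{\gamma_i}(Q,u^*)=u^*(L_i)$, and Lemma~\ref{lm:projection} gives
\[
v(\gamma_i)\ge w(L_i)-2=1+M_{\gamma_i}(Q,u^*)+\tfrac12u_a+|L_i\cap Q|-3.
\]
Every other direction of $Q$ has $v(\gamma)\ge1+M_\gamma(Q,u^*)$. Summing, and using \eqref{eq:ind} and Lemma~\ref{lm:weighted}, we find
\[
D(P)\ge D(Q)+G(Q,u^*)+\tfrac k2u_a+|Q|-O(1)\ge en+\tfrac{k-e}2u_a-O(1).
\]
So $k\le e$, as required.

\emph{Case 2: there are at least two heavy points.}
We may choose an $r$-flat $\Phi$, $r\ge1$, spanned by heavy points, such that all fibres outside $\Phi$ have size $o(n)$. A point off the line through two heavy points is determined by the two lines joining it to them. So $|Q\setminus\Phi|=O(1)$, and $|Q|=O(1)$ if $r\ge2$. The set $P_\Phi$ of points above $\Phi$ has size $n-o(n)$. It determines at least $rn-o(n)$ directions, by Result~\ref{res:Ungar} if $r=1$, and by Lemmas~\ref{lm:projection} and~\ref{lm:weighted} if $r\ge2$.

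At least $e-r$ flats $\Psi\supset\Phi$ of dimension $r+1$ contain a point $y\in Q\setminus\Phi$. Since $v(yx)\ge w_x$ for all $x\in Q\cap\Phi$, each of them contributes at least $|P_\Phi|$ further directions. So there are exactly $e-r$ such flats, each contributes $n+o(n)$ directions, and $D(P_\Phi)=rn+o(n)$.

Suppose that $y\ne y'$ lie in $Q\cap\Psi\setminus\Phi$, and let $g=g_{yy'}$ be as in Remark~\ref{rk:homothety}. Put $w_x=0$ for $x\notin Q$. Then $v(yx)\ge\max\{w_x,w_{g(x)}\}$ for all $x\in\Phi$, so
\[
\sum_{x\in\Phi}|w_x-w_{g(x)}|=o(n).
\]
For some fixed $j\ge2$, the $j$th and $(j+1)$st largest fibres differ in size by $\Omega(n)$. If $r\ge2$, we take $j$ to be the number of heavy points. Then $g$ permutes the $j$ points with the largest fibres, so it is the reflection in their centroid $c$. Hence each $\Psi$ contains either one point of $Q\setminus\Phi$, or two points symmetric about $c$.

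If $r=1$, then $Q$ is covered by $\Phi$ and $e-1$ further lines through $c$. If $r\ge2$, apply Lemma~\ref{lm:bounded} to $P_\Phi$. If $Q\cap\Phi$ is a simplex, it has no centre of symmetry. So each $\Psi$ contains only one further point, and $Q$ is a simplex, covered by the $e$ edges through a heavy vertex. Otherwise $c$ is the centre of the cross-polytope, and $Q$ is covered by $e$ lines through $c$.
\end{proof}

\subsection{Sets without a rich line}

We first find additive structure by counting homothetic triangles.

\begin{lemma}\label{lm:energy}
Suppose that $D(P)=O(n)$, that every line contains $o(n)$ points of $P$, and that every plane misses $\Omega(n)$ points of $P$. Then $E(Y_1,Y_2)=\Omega(n^3)$ for all $Y_1,Y_2\subset P$ of size $\Omega(n)$.
\end{lemma}

\begin{proof}
Consider non-degenerate triangles $(y_1,y_2,z)\in Y_1\times Y_2\times P$. The plane of a triangle has a line at infinity, which we call its \emph{trace}. We choose constants $K_1$, $K_2$ and $\theta$ below. Call a line at infinity \emph{special} if it contains more than $\theta n$ directions of $P$. There are $O(1)$ special lines, and each direction is determined by $o(n^2)$ pairs. So for all but $o(n^2)$ pairs $(y_1,y_2)$, at most one plane through $y_1y_2$ has a special trace. Hence at least $\beta n^3$ triangles have a trace that is not special, where $\beta>0$ does not depend on the constants.

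By Result~\ref{res:ST}, only $O(n^3/K_1)+o(n^3)$ triangles have a side on a line with more than $K_1$ points. Among the others, $y_1$ and the two directions at $y_1$ determine the triangle up to $K_1^2$ choices. So $O(K_1^2(1/K_2+\theta)n^3)$ of them have a trace with between $K_2$ and $\theta n$ directions. Choose $K_1$ large, and then $K_2$ large and $\theta$ small. We are left with $\Omega(n^3)$ \emph{good} triangles, whose sides have at most $K_1$ points and whose traces have at most $K_2$ directions.

The triple of side directions of a good triangle takes $O(n^2)$ values. So $\Omega(n^4)$ pairs of good triangles have parallel corresponding sides, and each such pair is related by a unique homothety $g$. Put $\rho_i(g)=|\{y\in Y_i:g(y)\in P\}|$. At most $K_1\eta n^4$ of the pairs have $\rho_1(g)\le\eta n$. Indeed, there are at most $K_1n^3$ choices for $y_2$, $z$ and their images, and these determine $g$. The same holds for $\rho_2$. Each $g$ accounts for at most $n^3$ pairs, so $\Omega(n)$ homotheties $g:x\mapsto\lambda_gx+t_g$ have $\rho_1(g),\rho_2(g)=\Omega(n)$.

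Let $\phi$ be a generic linear functional. Apply Result~\ref{res:Elekes} to the set $\phi(P)$ and the lines $y=\lambda_gx+\phi(t_g)$. Suppose that $\Omega(n)$ of these lines are concurrent. Their slopes are distinct, and the points $(\lambda_g,\phi(t_g))$ are collinear. By genericity, so are the points $(\lambda_g,t_g)$. This means that these homotheties all map some point $o$ to the same point $o'$. Some $p\in P\setminus\{o\}$ is mapped into $P$ by $\Omega(n)$ of them. Its images $o'+\lambda_g(p-o)$ are distinct and collinear, a contradiction.

So $\Omega(n)$ of the homotheties have the same ratio $\lambda$. They give $\Omega(n^3)$ solutions of $\lambda(y_1-y_2)=p_1-p_2$ with $y_i\in Y_i$ and $p_i\in P$. By the Cauchy--Schwarz inequality, the number of solutions is at most $E(Y_1,Y_2)^{1/2}n^{3/2}$.
\end{proof}

\begin{proposition}\label{prop:spread}
Let $3\le r\le d$, and let $P\subset\R^r$. If every line contains $o(n)$ points of $P$ and every hyperplane misses $\Omega(n)$ points of $P$, then $D(P)\ge(r-1)n+\Omega(n)$.
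\end{proposition}

\begin{proof}
Put $e=r-1$, and suppose that $D(P)\le(e+o(1))n$.

\emph{Step 1: choosing the direction.}
By Lemma~\ref{lm:energy} and Result~\ref{res:additive}(1), there is an $X\subset P$ with $|X|=\Omega(n)$ and $|X+X|=O(n)$. By Lemma~\ref{lm:long}, there is a direction $\delta$ with $\Lambda:=m_\delta(X)\to\infty$. Note that $\Lambda=o(n)$. Project along $\delta$, and let $\overline X$ be the image of $X$. Adding $\Lambda$ collinear points of $X$ to $X+X$ shows that
\[
|\overline X|\le|\overline X+\overline X|\le|3X|/\Lambda=O(n/\Lambda).
\]
Let $Y\subset P$ have size $\Omega(n)$. Since $E(X,Y)=\Omega(n^3)$, some translate of $X$ contains $\Omega(n)$ points of $Y$. Therefore
\begin{equation}\label{eq:fibres}
\text{$Y$ meets $\Omega(n/\Lambda)$ fibres, and some fibre contains $\Omega(\Lambda)$ points of $Y$.}
\end{equation}
Taking one point from each fibre, we see that $|Q|=o(n)$. Thus $u(Q)=n-o(n)$, $\max_x u_x=o(n)$, and $G(Q,u)\le(e+o(1))n$.

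\emph{Step 2: splitting the weights.}
Let $Q_t=\{x:u_x>t\}$. Let $t_0$ be maximal such that $S=\{x:u_x\ge t_0\}$ spans $\R^e$. Write $u=u'+u''$ with $u'=\min\{u,t_0\}$. The support $Q_{t_0}$ of $u''$ lies in a hyperplane, so $u'(Q)=\Omega(n)$.

Let $\beta_\gamma$ be the maximum of $\min\{u_x,u_y\}$ over the pairs $x,y\in Q$ with direction $\gamma$. For $t\le t_0$, \eqref{eq:ind} gives
\begin{equation}\label{eq:layers}
\sum_\gamma\min\{\beta_\gamma,t\}=\int_0^tD(Q_s)\,ds\ge(e-1)\int_0^t|Q_s|\,ds-o(n).
\end{equation}
For every direction $\gamma$ of $Q$ we have
\begin{equation}\label{eq:split}
M_\gamma(Q,u)\ge M_\gamma(S,u'')+2\min\{\beta_\gamma,t_0\},
\end{equation}
because a connecting line of $S$ has $u'$-weight at least $2t_0$, and $M_\gamma(Q,u)\ge2\beta_\gamma$. Summing, and applying Lemma~\ref{lm:weighted} to $S$, we get
\[
G(Q,u)\ge e\,u''(Q)+2(e-1)u'(Q)-o(n)=en+(e-2)u'(Q)-o(n).
\]
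This is a contradiction if $e\ge3$. So $e=2$, and the total slack in \eqref{eq:split} is $o(n)$.

Suppose that $u''(Q)=\Omega(n)$. The set $Q_{t_0}$ lies on a line $L$. Applying \eqref{eq:fibres} to the points above $Q_{t_0}$ gives $|Q_{t_0}|=\Omega(n/\Lambda)$. Applying it to the points not above $L$ gives $t_0=\Omega(\Lambda)$. So for the direction of $L$, the slack in \eqref{eq:split} is at least $t_0(|Q_{t_0}|-2)=\Omega(n)$. Hence $u''(Q)=o(n)$.

\emph{Step 3: large fibres are negligible.}
By \eqref{eq:fibres}, $Q$ has at least $R=\Omega(n/\Lambda)$ points off every line. Take $\epsilon$ from Lemma~\ref{lm:radial} with $K=2$, and put $t_1=n/(\epsilon R)=O(\Lambda)$. For $t\ge t_1$ we have $|Q_t|\le\epsilon R$, so $D(Q_t,Q)\ge2|Q_t|-2$. For all $t$ we have $D(Q_t,Q)\ge|Q_t|-1$. This follows from Result~\ref{res:Ungar}, or, if $Q_t$ is collinear, from a point of $Q$ off its line.

Let $\alpha_\gamma$ be the largest weight of a point on a connecting line with direction $\gamma$, and let $a$ be a point of maximum weight. Always $M_\gamma(Q,u)\ge\alpha_\gamma$. If $L$ is a connecting line through $a$ with direction $\gamma$, then even $M_\gamma(Q,u)\ge\alpha_\gamma+u(L\setminus\{a\})$. Therefore
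\[
G(Q,u)\ge u(Q)-u_a+\int_0^{u_a}D(Q_t,Q)\,dt\ge2n+\int_{t_1}^\infty|Q_t|\,dt-o(n),
\]
so the last integral is $o(n)$. With $t_2=\min\{t_0,t_1\}$, it follows that $\int_0^{t_2}|Q_t|\,dt=n-o(n)$. Now \eqref{eq:layers} gives
\begin{equation}\label{eq:excess}
G(Q,u)\ge2n-o(n)+\sum_\gamma\max\{M_\gamma(Q,u)-2t_2,\,0\}.
\end{equation}

\emph{Step 4: long lines in $Q$.}
Let $Z$ be the set of points of $\overline X$ with at least $\eta\Lambda$ points of $X$ above them. For a small constant $\eta>0$, at least half of $X$ lies above $Z$. Then $|Z|=\Omega(n/\Lambda)$ and $|Z+Z|=O(|Z|)$, and $u\ge\eta\Lambda/2$ on $Z$. Choose a constant $T\ge2$ with $T\eta\Lambda/2\ge4t_1$. If $m_\gamma(Z)\ge T$, then $M_\gamma(Q,u)-2t_2\ge m_\gamma(Z)\eta\Lambda/4$. By Lemma~\ref{lm:long}, the sum in \eqref{eq:excess} is $\Omega(n)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:planar}
Suppose that $D(P)\le(d-1)n+O(1)$, that every line contains $o(n)$ points of $P$, and that some plane $\pi$ contains $n-o(n)$ points of $P$. Then $P$ is a book.
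\end{proposition}

\begin{proof}
Let $X=P\cap\pi$ and $N=|X|$. Each solid through $\pi$ containing a further point of $P$ contributes at least $N$ directions not parallel to $\pi$. So there are exactly $d-2$ such solids. Let $B_i$ be the set of points off $\pi$ in the $i$th one, and let $D_i\ge N$ be its contribution. Say that $b=|B_1|$ is the largest of the sizes $|B_i|$. Since $D(P)\ge N-1+\sum_iD_i$, we have
\begin{equation}\label{eq:Di}
D_i-N=O(b)\qquad\text{for all $i$.}
\end{equation}
For a point $o$ in the projective closure of $\pi$, let $k(o)$ be the number of lines through $o$ that meet $X\setminus\{o\}$. Note that $k(o)\to\infty$ uniformly in $o$.

Suppose that $b\ge3$, and fix any $K$. Let $B^+$ be the larger part of $B_1$ on one side of $\pi$, so that $|B^+|-1\ge b/4$. We claim that $D_1-N\ge K(|B^+|-1)$, which contradicts \eqref{eq:Di} for large $K$. If $B^+$ is collinear, the claim follows from Lemma~\ref{lm:collinear}(1). Otherwise, send $\pi$ to infinity and apply Result~\ref{res:Ungar}. This shows that the connecting lines of $B^+$ meet the projective closure of $\pi$ in at least $|B^+|-1\ge2$ points. Since $b=o(n)$, Lemma~\ref{lm:radial} shows that one of these points has $k(o)\ge K(|B^+|-1)$. Now apply Lemma~\ref{lm:collinear}(1) to two points of $B^+$ collinear with $o$.

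So $b\le2$. If $B_i=\{p,q\}$, then $g=g_{pq}$ satisfies $|gX\setminus X|=O(1)$, by Remark~\ref{rk:homothety} and \eqref{eq:Di}. The same then holds for a product of two such maps. On the other hand, a homothety $h\neq\mathrm{id}$ of $\pi$ with positive ratio and centre $o$ has $|hX\setminus X|\ge k(o)\to\infty$. Hence each $g_{pq}$ is a point reflection, and all of them have the same centre $o$. Thus $P$ is a book, whose spine is any line of $\pi$ through $o$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

Suppose that there is a sequence of counterexamples $P$ with $n\to\infty$. By Proposition~\ref{prop:rich}, every line contains $o(n)$ points of $P$. Let $r\ge2$ be minimal such that, along some subsequence, an $r$-flat $\Phi$ contains $n-o(n)$ points of $P$. Along that subsequence, every $(r-1)$-flat misses $\Omega(n)$ points. Proposition~\ref{prop:planar} excludes $r=2$, so $r\ge3$. Choose $d-r$ points of $P$ that span $\R^d$ together with $\Phi$, and join them to the points of $P\cap\Phi$. By Proposition~\ref{prop:spread},
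\[
D(P)\ge D(P\cap\Phi)+(d-r)|P\cap\Phi|\ge(d-1)n+\Omega(n),
\]
a contradiction. \qed

\section{Sets attaining the minimum}\label{sec:min}

For $d=3$, the first family below is the classical bipyramid, see \cite{PPS1,PPS2}. The other two extend the planar two-column and exponential examples studied by Jamison \cite{Jamison}.

\begin{construction}\label{constr}
Let $r_1,\dots,r_d$ be positive integers. Each of the following sets spans $\R^d$, has odd size $n$, and determines $(d-1)(n-d)+1$ directions.
\begin{enumerate}[(i)]
\item The vertices and the centre $0$ of a regular polygon of even order in $\langle\e_1,\e_2\rangle$, together with $\pm\e_3,\dots,\pm\e_d$.
\item The point $0$ and the points $\pm\e_i+(2j-r_i+1)\e_d$, for $1\le i<d$ and $0\le j<r_i$, where some $r_i$ with $i<d$ exceeds $1$.
\item The point $0$ and the points $\pm2^j\e_i$, for $1\le i\le d$ and $0\le j<r_i$.
\end{enumerate}
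\end{construction}

\begin{proof}
In (i), with $N=n-2(d-2)$, there are $(N-1)+(d-2)N+2\binom{d-2}2$ directions. In (ii) there are $1+\sum_{i<d}(2r_i-1)+\sum_{i<j<d}2(r_i+r_j-1)$. In (iii) there are $d+\sum_{i<j}2(r_i+r_j-1)$. Each of these numbers equals $(d-1)(n-d)+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Since $f_d(n)\le(d-1)n$, the lower bound follows from Theorem~\ref{thm:structure} and Proposition~\ref{prop:book}. Construction~\ref{constr}(iii) attains it for all odd $n>2d$. For even $n$ we have $f_d(n)=f_d(n+1)$, so it suffices to delete $0$ from an example with $n+1$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extremal}]
The three cases occur by Construction~\ref{constr}. Conversely, $P$ is a book by Theorem~\ref{thm:structure}. We use the notation from the proof of Proposition~\ref{prop:book}. All the terms $\epsilon_0,\epsilon_i,\epsilon_{ij}$ in \eqref{eq:book} vanish. So $X$ is critical, and equality holds in Lemma~\ref{lm:cross}(1) for every pair $B_i,B_j$. By \eqref{eq:col} and \eqref{eq:noncol}, every $b_i$ is even. Moreover, a collinear $B_i$ meets both sides of $\pi$, and its line passes through a point of $X$.

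First suppose that every $B_i$ consists of two points. Then $D_i=N$. By Remark~\ref{rk:homothety}, $X$ is symmetric about the midpoint of $B_i$, which is a point of $X$. Since $X$ has only one centre of symmetry, (i) holds.

Next suppose that some $B_i$ is collinear with $b_i\ge4$, and let $o$ be the point where its line meets $\pi$. By \eqref{eq:col}, $X$ lies on two lines through $o$. By Lemma~\ref{lm:cross}(3), every other $B_j$ lies on a line through $o$. So (iii) holds.

In the remaining case, some $B_i$ is not collinear. By \eqref{eq:noncol}, equality holds in Lemma~\ref{lm:cross}(1) for $B_i$ and each of the sets $A$ and $B_j$, $j\ne i$. If each of these sets has two points, then we take the page of $B_i$ as $\pi$, and we are in the first case. Otherwise, Lemma~\ref{lm:cross}(3) shows that $B_i$, and each of these sets with at least four points, lies on two lines parallel to the spine. The same is trivially true for the sets with two points. Together with the spine we get at most $2d-1$ parallel lines, so (ii) holds.
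\end{proof}

\begin{remark}
Proposition~\ref{prop:book} holds for every $n$, but our proof of Theorem~\ref{thm:structure} requires $n$ to be large. We do not know whether $D(P)\ge f_d(n)$ holds for all sets of $n$ points spanning $\R^d$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AS} S. Adriaensen and P. Santonastaso, On the minimum size of linear sets, arXiv preprint, 2023.
\bibitem{AZ} M. Aigner and G. M. Ziegler, \emph{Proofs from THE BOOK}, Springer, 2010, chapter ``The slope problem''.
\bibitem{AP} N. Alon and R. Pinchasi, Distinct directions and distinct distances in $\R^d$, arXiv:2508.08870.
\bibitem{BS} A. Blokhuis and \'A. Seress, The number of directions determined by points in the three-dimensional Euclidean space, \emph{Discrete Comput. Geom.} 28 (2002), 491--494.
\bibitem{BF} L. V. Brailovsky and G. A. Freiman, On a product of finite subsets in a torsion-free group, \emph{J. Algebra} 130 (1990), 462--476.
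\bibitem{DV} J. De Beule and G. Van de Voorde, The minimum size of a linear set, \emph{J. Combin. Theory Ser. A} 164 (2019), 109--124.
\bibitem{DH} Z. Dvir and G. Hu, Sylvester--Gallai for arrangements of subspaces, \emph{Discrete Comput. Geom.} 56 (2016), 940--965.
\bibitem{Elekes} G. Elekes, On linear combinatorics I, \emph{Combinatorica} 17 (1997), 447--458.
\bibitem{Gr} D. J. Grynkiewicz, \emph{Structural Additive Theory}, Springer, 2013.
\bibitem{Jamison} R. E. Jamison, Structure of slope-critical configurations, \emph{Geom. Dedicata} 16 (1984), 249--277.
\bibitem{LS} V. F. Lev and P. Y. Smeliansky, On addition of two distinct sets of integers, \emph{Acta Arith.} 70 (1995), 85--91.
\bibitem{PPS1} J. Pach, R. Pinchasi and M. Sharir, On the number of directions determined by a three-dimensional points set, \emph{J. Combin. Theory Ser. A} 108 (2004), 1--16.
\bibitem{PPS2} J. Pach, R. Pinchasi and M. Sharir, Solution of Scott's problem on the number of directions determined by a point set in 3-space, \emph{Discrete Comput. Geom.} 38 (2007), 399--441.
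\bibitem{PRRW} G. Petridis, O. Roche-Newton, M. Rudnev and A. Warren, An energy bound in the affine group, arXiv:1911.03401.
\bibitem{Ruzsa} I. Z. Ruzsa, Sum of sets in several dimensions, \emph{Combinatorica} 14 (1994), 485--490.
\bibitem{Sanders} T. Sanders, On a non-abelian Balog--Szemer\'edi-type lemma, arXiv:0912.0306.
\bibitem{Scott} P. R. Scott, On the sets of directions determined by $n$ points, \emph{Amer. Math. Monthly} 77 (1970), 502--505.
\bibitem{Stanchescu} Y. Stanchescu, On addition of two distinct sets of integers, \emph{Acta Arith.} 75 (1996), 191--194.
\bibitem{ST} E. Szemer\'edi and W. T. Trotter, Extremal problems in discrete geometry, \emph{Combinatorica} 3 (1983), 381--392.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{Ungar} P. Ungar, $2N$ noncollinear points determine at least $2N$ directions, \emph{J. Combin. Theory Ser. A} 33 (1982), 343--347.
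\end{thebibliography}

\end{document}
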